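\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{corl}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\EH{\mathrm{EH}}
\def\fin{\mathrm{fin}}
\def\half{\tfrac12}

\title{Non-renormalizability of Einstein gravity at every loop order\\ beyond the first}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that pure Einstein gravity in four dimensions has an ultraviolet logarithm of degree exactly $L-1$ at every loop order $L\geq 2$. Its coefficient in the all-plus four-graviton amplitude is obtained from the known two-loop coefficient by iterating an explicit operator, which preserves positivity. It follows that no family of actions with finitely many derivatives is stable under renormalization, even up to field redefinitions.
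\end{abstract}

\section{Introduction}
General relativity is the textbook example of a non-renormalizable field theory. Newton's constant has the dimension of an area, so each new loop order allows counterterms with two more derivatives, and one expects to need infinitely many of them.

Power counting, however, only tells us which counterterms are {\it allowed}. Whether they occur is another matter. At one loop, 't~Hooft and Veltman found that pure gravity is finite on shell \cite{HV74}. At two loops, Goroff and Sagnotti \cite{GS86} and van de Ven \cite{Ven92} found a divergence. It was understood much later that the value of this pole depends on evanescent operators, and that the meaningful quantity is the dependence on the renormalization scale, which is non-zero too \cite{BCC15,BCDE17}. Direct calculation cannot decide whether the phenomenon persists at all higher orders.

Relations between different loop orders appear in the Hopf algebraic approach to gauge theories. Van Suijlekom showed in \cite{Sui08} that, once the Slavnov--Taylor identities are imposed, the Connes--Kreimer coproduct can be written in terms of Green's functions alone. The subdivergences of a whole loop order are then described by whole Green's functions of lower order, and no individual graph has to be examined. The corresponding identities for gravity have been studied in \cite{Kre08,KS09,Pri22}, partly in the hope that they might tame the theory.

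Here we use the renormalization group to obtain a lower bound on the divergences. We show that for every $L\ge2$ the couplings with $2L+2$ derivatives run as a polynomial of degree exactly $L-1$ in the logarithm of the scale, whatever their initial values. Iterating the renormalization group equation reduces the leading coefficient to one two-loop quantity and $L-2$ one-loop quantities. A helicity selection rule closes this recursion on a single four-graviton amplitude. The main step is then to write the recursion in a form that has no minus signs.

That leading logarithms in a non-renormalizable theory are fixed by low loop orders is well known \cite{Kaz88,BC03}. For scalar theories they were computed from unitarity and partial waves in \cite{KPV10}, and relations between the poles of pure gravity were discussed in \cite{Sol21}. Our one-loop calculation follows the on-shell methods of \cite{CW16,BFHP21,BHRSW22}. The closest earlier results are the two-loop calculation in \cite{BCDE17} and the finding of Dunbar, Godwin, Jehu and Perkins \cite{DGJP18} that an $R^3$ interaction requires an $R^4$ counterterm, which is the first step of our recursion. We know of no earlier proof that infinitely many loop orders are affected.

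We work in formal perturbation theory and take three results from the literature: the general renormalization theorem for gravity (Theorem \ref{thm:ren}), the one-loop unitarity formula, and the two-loop scale dependence (statements (I) and (II) in Section 4). The last corollary, on amplitudes and poles, uses the standard factorization of infrared divergences as well.

Section 2 collects what we need from perturbative gravity. In Section 3 we introduce the Hopf algebra of the gravitational couplings and extract the leading logarithms. Section 4 contains the recursion, its positivity and the main theorem. An integral identity is proved in the appendix.

\section{Preliminaries on perturbative quantum gravity}
We consider a metric $g=\eta+h$ on $\R^4$, with vanishing cosmological constant. All functionals are formal series in $h$, and total derivatives are dropped. The Einstein--Hilbert action is written as $S_\EH/16\pi G$.

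An {\bf invariant of weight $L$} is the integral of $\sqrt{-g}$ times a linear combination of complete contractions of Riemann tensors and their covariant derivatives, with $2L+2$ derivatives of the metric in total. It is called {\bf redundant} if it has the form $\int\sqrt{-g}\,R_{\mu\nu}V^{\mu\nu}$ for a local tensor $V$. These are the invariants produced by infinitesimal redefinitions of the metric in $S_\EH$. For $L\geq1$ we write $\cC_L$ for the finite-dimensional space of invariants of weight $L$ modulo redundant ones.

\begin{ex}
In weight one, the square of the Riemann tensor differs from the Gauss--Bonnet density by redundant terms. That density is a total derivative in four dimensions, so
\begin{equation}\label{C1}
\cC_1=0.
\end{equation}
The space $\cC_2$ is spanned by the Goroff--Sagnotti invariant $\int\sqrt{-g}\,R^{\mu\nu}{}_{\rho\sigma}R^{\rho\sigma}{}_{\alpha\beta}R^{\alpha\beta}{}_{\mu\nu}$.
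\end{ex}

We fix invariants $O_a$, of weights $w(a)\geq2$, that represent bases of the spaces $\cC_L$, and consider the action $S_c/16\pi G$ with
$$
S_c=S_\EH+\sum_a c_aO_a .
$$
The $c_a$ are the {\bf couplings}. Those of weight $L$ form a vector $c_{(L)}\in\cC_L$, and Einstein gravity is the point $c=0$. With $\mu$ the renormalization scale, we put
$$
\lambda=\frac{G}{2\pi},\qquad \ell=\log\mu^2 .
$$
Powers of $\lambda$ count loops. We give $\lambda$ weight $1$ and $c_a$ weight $w(a)$. By dimensional analysis, a monomial of weight $L$ in these parameters always multiplies a functional with the dimension of an invariant of weight $L$.

To quantize, one adds to $S_\EH$ the usual gauge fixing, ghost and antifield terms. We call the result $S_0$ and write $(\,\cdot\,,\cdot\,)$ for the antibracket. The theory is regularized in $4-2\epsilon$ dimensions. There one has additional, {\bf evanescent}, invariants, which vanish in four dimensions; the Gauss--Bonnet term is the first of them.

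We choose all representatives, evanescent or not, to be at least cubic in $h$. This is possible because, by partial integration and the Bianchi identities, an invariant quadratic in the curvature is a combination of redundant terms, terms at least cubic in the curvature, and the Gauss--Bonnet term. The bilinear part of the last is a total derivative in any dimension.

As in \cite{GW96}, the divergences are removed by adding poles to the coefficients of the invariants and performing a canonical transformation. The renormalized coefficients of the evanescent invariants are set to zero. Let $\Gamma/16\pi G$ be the resulting generating functional of one-particle irreducible Green's functions at $\epsilon=0$. Thus $\Gamma=S_0+\sum c_aO_a+O(\lambda)$. Its properties are summarized in the following known theorem, in which local functionals are understood to be Poincar\'e and parity invariant and independent of $\mu$.

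\begin{thm}\label{thm:ren}
\begin{enumerate}
\item[(a)] {\rm(Slavnov--Taylor identities \cite{GW96})} One has $(\Gamma,\Gamma)=0$.
\item[(b)] {\rm(Action principle \cite{BM77,Bon80,PS95})} Each local functional $Y$ has a renormalized {\rm insertion} $Y\cdot\Gamma=Y+O(\lambda)$, and this notion is extended linearly to power series in $\lambda$ and $c$. The derivatives $\partial\Gamma/\partial\ell$ and $\partial\Gamma/\partial c_a$ are insertions, and $(\Gamma,\cdot\,)$ maps insertions to insertions.
\item[(c)] {\rm(Local cohomology \cite{BBH95})} A local functional $Y$ of ghost number zero with $(S_0,Y)=0$ is the sum of an invariant and a term $(S_0,\Psi)$ with $\Psi$ local. Redundant invariants are of the latter form.
\end{enumerate}
\end{thm}

The insertions in (b) are four-dimensional: at $\epsilon=0$ an evanescent insertion is a combination of ordinary ones \cite{Bon80}. Evanescent couplings will therefore not appear in the renormalization group equation (cf.\ \cite{DG91}).

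\subsection{Graviton amplitudes}
We will recognize non-zero elements of $\cC_L$ by their scattering amplitudes. Consider four gravitons, all counted as outgoing, with Mandelstam variables satisfying $s+t+u=0$. The symmetric polynomials in these variables are freely generated by
$$
q=\half(s^2+t^2+u^2)=s^2-tu,\qquad p=stu .
$$
Both are positive in the physical region $s>0>t,u$.

In Einstein gravity the tree amplitude vanishes unless exactly two helicities are positive. In spinor notation it is then
\begin{equation}\label{einstein}
M_\EH(1^+,2^+,3^-,4^-)=8\pi G\,\frac{[12]^4\langle34\rangle^4}{stu}.
\end{equation}
The {\bf all-plus amplitude} is the one with four positive helicities. It is a function of $s,t,u$ times the permutation invariant phase
$$
\Theta=\left(\frac{[12][34]}{\langle12\rangle\langle34\rangle}\right)^2=\frac{[12]^4[34]^4}{s^4}.
$$
For an invariant $O$, we write the part linear in $O$ of the all-plus tree amplitude of $S_\EH+O$ as
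$$
8\pi G\,\Theta\;\tau(O).
$$
If $O$ has weight $L$, then $\tau(O)$ is a symmetric function of $s,t,u$, homogeneous of degree $L+1$. Tree amplitudes are unchanged by local field redefinitions, so $\tau$ is a well-defined linear map on $\cC_L$.

\section{The Hopf algebra of gravitational couplings}
For comparison, let us recall the mechanism of \cite{Sui08}. Each vertex $v$ of a gauge theory has a charge $X_v$, a certain ratio of Green's functions. The Slavnov--Taylor identities equate these charges and generate a Hopf ideal. In the quotient, the coproduct of a Green's function is obtained by substituting the common charge for the coupling constant.

In gravity, general covariance ties together the infinitely many vertices that come from one invariant, so there should be one charge for each $O_a$. The form of this statement that we need is the following. Its proof is the usual induction of algebraic renormalization \cite{PS95}.

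\begin{prop}\label{prop:rg}
There are polynomials $\beta_a(\lambda,c)$, homogeneous of weight $w(a)$ and divisible by $\lambda$, and a series $\Psi$ of local functionals such that
\begin{equation}\label{rg}
\left(\frac{\partial}{\partial\ell}+D\right)\Gamma=(\Gamma,\Psi\cdot\Gamma),\qquad D=\sum_a\beta_a\frac{\partial}{\partial c_a}.
\end{equation}
\end{prop}
\begin{proof}
We use induction on the weight in $(\lambda,c)$, starting from $\beta=0$ and $\Psi=0$. Suppose that $\beta$ and $\Psi$, both divisible by $\lambda$, have been chosen so that the difference $E$ of the two sides of \eqref{rg} has no terms of weight less than $L$, where $L\geq1$.

By Theorem \ref{thm:ren}(b), $E$ is an insertion. Its part $E_L$ of weight $L$ is therefore local and independent of $\mu$. It is divisible by $\lambda$, since $\partial\Gamma/\partial\ell$ is. By (a), the operator $(\Gamma,\cdot\,)$ squares to zero and annihilates the derivatives of $\Gamma$ with respect to $\ell$ and $c_a$. Hence $(\Gamma,E)=0$, and in lowest weight $(S_0,E_L)=0$. By (c) and dimensional analysis,
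$$
E_L=-\sum_{w(a)=L}\beta_aO_a+(S_0,\Psi_L),
$$
with $\beta_a$ and $\Psi_L$ of weight $L$ and divisible by $\lambda$. Including these terms in $D$ and $\Psi$ cancels $E_L$ and otherwise changes $E$ only in higher weight.
\end{proof}

The right-hand side of \eqref{rg} is an infinitesimal canonical transformation. Up to such transformations, a change of scale is compensated by letting the couplings run according to the {\bf renormalization group equation}
\begin{equation}\label{flow}
\frac{dc_a}{d\ell}=\beta_a(\lambda,c).
\end{equation}
Newton's constant does not run. Renormalization thus acts by substitutions in the couplings that preserve the weight. These substitutions are described by a Hopf algebra, as in \cite{CK01,Sui08}.

\begin{defn}
Let $H$ be the free commutative algebra on symbols $X_{a;j,m}$, where $j\geq1$ and $m$ is a multi-index such that $\lambda^jc^m$ has weight $w(a)$. The {\rm charge} of $O_a$ is
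$$
X_a=c_a+\sum_{j\geq1,\,m}X_{a;j,m}\,\lambda^jc^m .
$$
The counit sends $X_a$ to $c_a$, and the coproduct is defined, coefficient by coefficient, by
\begin{equation}\label{cop}
\Delta(X_a)=X_a\otimes1+\sum_{j\geq1,\,m}\lambda^jX^m\otimes X_{a;j,m},\qquad X^m=\prod_bX_b^{m_b}.
\end{equation}
\end{defn}

One may think of $X_{a;j,m}$ as the $j$-loop Green's function of type $O_a$ with $m_b$ vertices taken from $O_b$. A character $\phi$ of $H$ is the same thing as a substitution $c_a\mapsto\phi(X_a)$, and \eqref{cop} says that convolution is composition of substitutions. In particular $\Delta$ is coassociative. The loop number $j$ makes $H$ a connected graded bialgebra, hence a Hopf algebra.

\subsection{Leading logarithms}
The polynomials $\beta_a$ define an infinitesimal character $\beta$ of $H$ by $\beta(X_a)=\beta_a$. Since $\beta(X^m)=Dc^m$, Eq.~\eqref{cop} gives $(\beta\ast\phi)(X_a)=D\phi(X_a)$ for every linear form $\phi$ on $H$. The solution of \eqref{flow} with initial value $c$ is
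\begin{equation}\label{exp}
c_a(\ell)=\exp_\ast(\ell\beta)(X_a)=\sum_{n\geq0}\frac{\ell^n}{n!}D^nc_a .
\end{equation}

Two pieces of $\beta$ will matter. The first is the part of the one-loop term that is linear in the couplings. We write it as $\lambda\gamma(c)$, with linear maps
$$
\gamma:\cC_L\to\cC_{L+1}.
$$
The second is the component of weight two. There are no couplings of weight one, so it has the form
$$
Dc_{(2)}=\lambda^2b,\qquad b\in\cC_2 .
$$

\begin{prop}\label{prop:ll}
For $L\geq2$, the running coupling $c_{(L)}(\ell)$ is a polynomial in $\ell$ of degree at most $L-1$. For every initial value, the coefficient of $\ell^{L-1}$ is
$$
\frac{\lambda^L}{(L-1)!}\,\gamma^{L-2}b .
$$
\end{prop}
\begin{proof}
The operator $D$ preserves the weight and raises the power of $\lambda$. So $D^{L-2}c_{(L)}$ is $\lambda^{L-2}$ times a polynomial of weight two. By \eqref{C1} this means that
$$
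D^{L-2}c_{(L)}=\lambda^{L-2}A\,c_{(2)}+\lambda^Lv
$$
for a linear map $A:\cC_2\to\cC_L$ and a constant vector $v$. Only the one-loop part of $D$ can contribute to the first term. That part has no term independent of $c$, because such a term would lie in $\cC_1$. Hence it never lowers the degree in $c$, while its non-linear terms raise the degree. Only $\gamma$ remains, and $A=\gamma^{L-2}$.

Applying $D$ once more gives $D^{L-1}c_{(L)}=\lambda^L\gamma^{L-2}b$, and then $D^Lc_{(L)}=0$. The claim follows from \eqref{exp}.
\end{proof}

\begin{rem}
This coefficient is independent of the renormalization scheme and of the representatives $O_a$. A change in either adds to $c_{(L)}$ a polynomial of weight $L$ in which every monomial is divisible by $\lambda$ or is non-linear in $c$. Along a solution of \eqref{flow}, such a monomial has degree at most $L-2$ in $\ell$.
\end{rem}

\section{The all-plus amplitude at every loop order}
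It remains to show that $\gamma^{L-2}b$ never vanishes. We use the following two published results.

\begin{enumerate}
\item[(I)] {\it One loop} \cite{DN97,ACK10,BHRSW22}. Up to a rational function and terms of order $\epsilon$, a one-loop four-graviton amplitude of $S_c$ is a combination of scalar box, triangle and bubble integrals, whose coefficients are determined by the four-dimensional unitarity cuts. Let $B_x$ be the coefficient of the bubble $1/\epsilon-\log(-x/\mu^2)+2$ in the channel $x=s,t,u$. There are no collinear divergences, and the soft divergences are carried by the boxes and triangles, so the ultraviolet pole is $(B_s+B_t+B_u)/\epsilon$. For the all-plus amplitude, to first order in an invariant $O$, this says that
\begin{equation}\label{oneloop}
8\pi G\,\Theta\,\lambda\,\tau(\gamma O)=-(B_s+B_t+B_u).
\end{equation}
\item[(II)] {\it Two loops} \cite{BCC15,BCDE17}; see also \cite{Abr20}. The renormalized two-loop all-plus amplitude of Einstein gravity depends on the renormalization scale through the term $-8\pi G\,\Theta\,\lambda^2\ell\,p/4$. Equivalently, the Goroff--Sagnotti coupling runs with
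\begin{equation}\label{twoloop}
\tau(b)=\tfrac14\,p .
\end{equation}
\end{enumerate}

The following operator will describe the action of $\gamma$ on all-plus amplitudes. For a polynomial $P(q,p)$, put
\begin{multline}\label{T}
TP=\sum_{x=s,t,u}x\,\Bigg[\,2\int_0^1\frac{P\big(rq+(1-r)x^2,\;rp\big)-P(q,p)}{1-r}\,dr\\
+4\int_0^1\frac{P\big(r^2q+\frac34(1-r^2)x^2,\;r^2p+\frac14(1-r^2)x^3\big)-P(q,p)}{1-r^2}\,dr\Bigg].
\end{multline}
Both integrands are polynomials. Thus $TP$ is a symmetric polynomial in $s,t,u$, that is, again a polynomial in $q$ and $p$. The operator $T$ raises the degree in $s,t,u$ by one.

\begin{prop}\label{prop:closed}
If $O\in\cC_L$ and $\tau(O)$ is a polynomial, then $\tau(\gamma O)=-T\tau(O)$.
\end{prop}
\begin{proof}
Put $P=\tau(O)$. We compute $B_s$ in the centre-of-mass frame. Let the unit vectors $n$, $n'$ and $k$ be the axes of the pair $1,2$, of the pair $3,4$ and of the two cut gravitons. With $z=n\cdot n'$ we have $tu=s^2(1-z^2)/4$, so at fixed $s$ the function $P$ is the even polynomial
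\begin{equation}\label{F}
F(z)=P\left(\tfrac14s^2(3+z^2),\ \tfrac14s^3(1-z^2)\right).
\end{equation}
We normalize the cut so that the cut of the bubble is $\pi$. It is then $1/32\pi$ times the average over $k$ of the product of the two tree amplitudes, summed over the helicities of the cut lines. The constant consists of $1/2$ from the optical theorem, $1/2$ for identical particles, and the phase space volume $1/8\pi$.

To first order in $O$, one of the two trees is an Einstein amplitude. Suppose it is the one that contains $1^+$ and $2^+$. It vanishes unless both cut gravitons leave it with negative helicity, and then the other tree is the all-plus amplitude of $O$. This is why the recursion closes on $\tau(O)$. In the product of \eqref{einstein} with this amplitude, the spinors of the cut lines combine to $s^4$. The product is
$$
8\pi G\,\Theta\cdot16\pi G\,s\left(\frac1{1-k\cdot n}+\frac1{1+k\cdot n}\right)F(k\cdot n').
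$$
The other position of the Einstein amplitude gives the same expression with $n$ and $n'$ exchanged. Since $F$ is even, the four terms contribute equally to $B_s$.

The denominator $1-k\cdot n$ is proportional to the inverse of the uncut propagator of a triangle. Let $k_\pm$ be the two complex null components of $k$ transverse to $n$, so that $k_+k_-=1-(k\cdot n)^2$. On the unit sphere we can write
$$
F(k\cdot n')=F(z)+\sum_{i\geq1}\big(f_i^+k_+^i+f_i^-k_-^i\big)+(1-k\cdot n)\,Q(k)
$$
with constants $f_i^\pm$ and a polynomial $Q$. The first term gives a scalar triangle. The terms $k_\pm^i$ give triangle integrals that vanish by rotational symmetry around $n$. The last term cancels the propagator, and contributes to the bubble through the average of $Q$. This average is $-\cH F(z)$, where
\begin{equation}\label{H}
\cH F(z)=\int_{S^2}\frac{d\Omega_k}{4\pi}\,\frac{F(z)-F(k\cdot n')}{1-k\cdot n}.
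\end{equation}
Collecting the factors, we find
$$
\frac{B_s}{8\pi G\,\Theta}=-\frac1\pi\cdot\frac1{32\pi}\cdot4\cdot16\pi G\,s\,\cH F=-4\lambda\,s\,\cH F .
$$

The arguments of $P$ in \eqref{F} are affine functions of $z^2$. They equal $(s^2,0)$ at $z^2=1$ and $(\frac34s^2,\frac14s^3)$ at $z^2=0$. Lemma \ref{lma:H} in the appendix therefore identifies $-4s\,\cH F$ with the term $x=s$ of \eqref{T}. The other two channels follow from the permutation symmetry of $\Theta$ and $P$. Hence $B_s+B_t+B_u=8\pi G\,\Theta\,\lambda\,TP$, and \eqref{oneloop} completes the proof.
\end{proof}

Formula \eqref{T} contains subtractions, and $s,t,u$ do not have the same sign, so cancellations still seem possible. They are excluded by momentum conservation. Let us call a polynomial in $q$ and $p$ {\bf positive} if it is non-zero, has no constant term and has no negative coefficients.

\begin{prop}\label{prop:pos}
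The operator $T$ maps positive polynomials to positive polynomials.
\end{prop}
\begin{proof}
Since $s+t+u=0$, we may add to the square bracket in \eqref{T} any quantity that does not depend on $x$. We use this to replace the subtracted term $P(q,p)$ by $P(rq,rp)$ in the first integral, and by $P(r^2q,r^2p)$ in the second. Both changes are convergent integrals independent of $x$.

Now expand the numerators by the binomial theorem, treating $x$ as a separate variable. The new subtractions remove exactly the terms without $x$. Every remaining term has a non-negative coefficient and contains a factor $1-r$, respectively $1-r^2$, which cancels the denominator. After integration, the bracket is a polynomial in $q,p,x$ with non-negative coefficients, divisible by $x^2$. It is non-zero, because every non-constant monomial of $P$ contributes to the second integral.

Thus $TP$ is a non-empty sum, with positive coefficients, of terms $q^ip^j\pi_m$, where $m\geq3$ and $\pi_m=s^m+t^m+u^m$. The numbers $s,t,u$ are the roots of $x^3=qx+p$, so
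$$
\pi_1=0,\qquad\pi_2=2q,\qquad\pi_3=3p,\qquad\pi_m=q\,\pi_{m-2}+p\,\pi_{m-3}\quad(m\geq4).
$$
By induction $\pi_m$ is positive for all $m\geq2$, and hence so is $TP$.
\end{proof}

\begin{ex}\label{ex:T}
For $P=q$ and $P=p$ the bracket in the last proof equals $5x^2$ and $x^3$, respectively. Continuing in this way, one finds
$$
Tq=15p,\qquad Tp=2q^2,\qquad T^2p=49\,qp,\qquad T^3p=\tfrac{245}{6}\,(2q^3+9p^2).
$$
The first equation provides a check on the normalization. The one-loop all-plus amplitude of Einstein gravity is $-8\pi G\,\Theta\,\lambda q/60$. Using it in place of the tree amplitude of $O$ in the above cut gives $\lambda T(-\lambda q/60)=-\lambda^2p/4$, in agreement with {\rm(II)}. This is the calculation of \cite{BCDE17}. The second equation corresponds to the $R^4$ counterterm of \cite{DGJP18}.
\end{ex}

We can now state our main result.

\begin{thm}\label{thm:main}
Let $c(\ell)$ be any solution of the renormalization group equation of pure gravity, for instance the one that passes through the Einstein--Hilbert action. For every $L\geq2$, the coupling $c_{(L)}(\ell)\in\cC_L$ is a polynomial in $\ell$ of degree exactly $L-1$. Its all-plus amplitude is
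\begin{equation}\label{main}
\tau\big(c_{(L)}(\ell)\big)=\frac{(-\lambda)^L\,\ell^{L-1}}{4\,(L-1)!}\;T^{L-2}p+\text{terms of lower degree in }\ell,
\end{equation}
and $T^{L-2}p>0$ throughout the physical region $s>0>t,u$.
\end{thm}
\begin{proof}
Starting from \eqref{twoloop} and applying Proposition \ref{prop:closed} repeatedly, we obtain
$$
\tau(\gamma^{L-2}b)=\tfrac14(-T)^{L-2}p .
$$
Together with Proposition \ref{prop:ll}, this gives \eqref{main}. By Proposition \ref{prop:pos} the polynomial $T^{L-2}p$ is positive, so it takes strictly positive values when $q,p>0$. In particular $\gamma^{L-2}b\neq0$ in $\cC_L$.
\end{proof}

So at each loop order $L\geq2$ an interaction with $2L+2$ derivatives is generated that does not vanish on shell, and no choice of the other couplings can prevent it from running.

One could still hope that these infinitely many interactions come from a finite action written in other variables. Indeed, eliminating finitely many redundant terms may produce infinitely many non-redundant ones. This is not what happens.

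\begin{corl}[No finite action]
Let $c(\ell)$ be any solution of \eqref{flow}, with $\lambda>0$. For all $\ell$ outside a countable set, no formal local redefinition of the metric takes $S_{c(\ell)}$ to the sum of $S_\EH$ and finitely many invariants of positive weight, redundant or not.
\end{corl}
\begin{proof}
We first bound $T$. Let $\|P\|$ be the supremum of $|P|$ on the convex set
$$
\Omega=\{(q,p)\in\C^2:|q|+|p|\leq1\}.
$$
For $(q,p)\in\Omega$, the roots of $x^3=qx+p$ satisfy $|x|\leq1$. Hence $(x^2,0)$ and $(\frac34x^2,\frac14x^3)$ lie in $\Omega$, and by convexity so do all arguments of $P$ in \eqref{T}. Suppose $P$ has degree $n\geq2$ in $s,t,u$. Each numerator in \eqref{T} is then of the form $\varphi(r)-\varphi(1)$, where $\varphi$ is a polynomial of degree at most $n$ bounded by $\|P\|$ on $[0,1]$. Markov's inequality gives $|\varphi'|\leq2n^2\|P\|$ there. Each of the integrals is therefore bounded by
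$$
\|P\|\int_0^1\min\Big(2n^2,\frac2{1-r}\Big)dr=(2+4\log n)\,\|P\| .
$$
It follows that $\|T^kp\|\leq\big(36+72\log(k+3)\big)^k$.

Now take the full all-plus tree amplitude of $S_{c(\ell)}$ at $(s,t,u)=y\,(1,-\half,-\half)$, and divide it by $8\pi G\,\Theta\,y$. This gives a formal series $\sum_{L\geq2}a_L(\ell)y^L$. The coefficient $a_L$ is a polynomial of weight $L$ in the couplings, and its linear part is $\tau(c_{(L)})$ evaluated at $(q,p)=(\frac34,\frac14)\in\Omega$. Its non-linear terms have degree at most $L-2$ in $\ell$. By Theorem \ref{thm:main},
$$
a_L(\ell)=\alpha_L\ell^{L-1}+\text{lower terms},\qquad
\alpha_L=\frac{(-\lambda)^L}{4\,(L-1)!}\,(T^{L-2}p)\big(\tfrac34,\tfrac14\big)\neq0 .
$$
By the above bound, $\sum\alpha_Ly^L$ is an entire function. It is not a polynomial, and so it is not rational.

On the other hand, an action with finitely many derivatives has polynomial vertices, and its bilinear terms sum to a rational propagator. If $S_{c(\ell)}$ is equivalent to such an action, then $\sum a_L(\ell)y^L$ is rational. By Kronecker's criterion, rationality is equivalent to the vanishing of the Hankel determinants
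$$
d_n(\ell)=\det\big(a_{2+i+j}(\ell)\big)_{0\leq i,j\leq n}
$$
for all sufficiently large $n$. Suppose this happens for uncountably many $\ell$. Then there is an $n_0$ such that the polynomials $d_n$ with $n\geq n_0$ have infinitely many common zeros, and hence vanish identically. The coefficient of $\ell^{(n+1)^2}$ in $d_n$ is $\det(\alpha_{2+i+j})$. Kronecker's criterion would then make $\sum\alpha_Ly^L$ rational, a contradiction.
\end{proof}

Finally, let us translate the theorem into a statement on loop amplitudes and on the poles of dimensional regularization. For this we need one more standard result.

\begin{enumerate}
\item[(III)] {\it Infrared factorization} \cite{Wei65,NS11,ASS11}. The infrared divergences of a graviton amplitude are given by the exponential of the one-loop soft factor. We express this factor in the bare Newton constant and a fixed infrared scale. After division by it, the renormalized amplitude has a limit $M_\fin$ at $\epsilon=0$. Canonical transformations do not affect amplitudes, and \eqref{rg} takes the usual on-shell form $(\partial/\partial\ell+D)M_\fin=0$.
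\end{enumerate}

Up to a canonical transformation, the bare action of Einstein gravity is
$$
\frac{1}{16\pi G\mu^{2\epsilon}}\Big(S_\EH+\sum_{L\geq1}\lambda^LK_L\Big).
$$
Here the {\bf counterterm} $K_L$ is a combination of the chosen non-redundant invariants of weight $L$, including the evanescent ones, with poles in $\epsilon$ as coefficients.

\begin{corl}[Logarithms and poles]
For every $L\geq2$, the $L$-loop term of the all-plus amplitude $M_\fin$ of Einstein gravity is a polynomial in $\ell$ of degree exactly $L-1$, with leading term
$$
-8\pi G\,\Theta\;\frac{\lambda^L\ell^{L-1}}{4\,(L-1)!}\;T^{L-2}p .
$$
Moreover, $K_{L'}\neq0$ for some $L'$ with $(L-1)/4\leq L'\leq L$. In particular, infinitely many of the counterterms are non-zero.
\end{corl}
\begin{proof}
Let $c(\ell)$ be the solution of \eqref{flow} with $c(0)=0$. By (III), the amplitude with couplings $0$ at scale $\ell$ equals the amplitude with couplings $c(-\ell)$ at scale $0$. In the latter, a term of weight $L$ with $j$ loops and $k\geq1$ couplings has degree at most $L-j-k$ in $\ell$, and the terms without couplings are constant. So only $j=0$, $k=1$ contributes to $\ell^{L-1}$, and \eqref{main} gives the first claim.

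Before taking the limit $\epsilon\to0$, the same $L$-loop term can be computed from the bare action. It has the form $\sum_{j=0}^Le^{j\epsilon\ell}A_j(\epsilon)$, where $j$ counts the loop integrations, including those in the soft factor. A connected four-point graph with $j$ loops and vertices of valence $N(v)$ satisfies
$$
\sum_v\big(N(v)-2\big)=2j+2 .
$$
All vertices are at least cubic, so for $j\leq1$ there are at most four of them. In $A_0$ and $A_1$ their weights add up to $L$ and $L-1$, respectively. If $K_{L'}$ vanished in the stated range, we would thus have $A_0=A_1=0$. The sum would then be annihilated by $\prod_{j=2}^L(\partial/\partial\ell-j\epsilon)$, and its limit by $(\partial/\partial\ell)^{L-1}$. This contradicts the first claim.
\end{proof}

With Example \ref{ex:T}, the leading logarithms of $M_\fin$ through five loops are
$$
-2\pi G\,\Theta\left(\lambda^2\ell\,p+\lambda^3\ell^2q^2+\tfrac{49}{6}\lambda^4\ell^3qp+\tfrac{245}{144}\lambda^5\ell^4(2q^3+9p^2)\right).
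$$
Note that the statement for {\it every} $L\geq2$ concerns the logarithms. We do not determine the individual poles $K_L$, which depend on the evanescent operators already at two loops \cite{BCC15}.

\appendix
\section{An integral operator on the sphere}
We derive here the formula for the operator \eqref{H} that was used in Proposition \ref{prop:closed}. The diagonalization of the auxiliary operator $\cK$ below is due to Tuck \cite{Tuc64}.

\begin{lma}\label{lma:H}
If $F(z)=f(z^2)$ for a polynomial $f$, then
$$
\cH F(z)=\frac12\int_0^1\frac{f(z^2)-f(rz^2+1-r)}{1-r}\,dr+\int_0^1\frac{f(z^2)-f(r^2z^2)}{1-r^2}\,dr .
$$
\end{lma}
\begin{proof}
Let $\mathsf P_J$ be the Legendre polynomials. By the addition theorem, the average of $\mathsf P_J(k\cdot n')$ over rotations of $k$ around $n$ is $\mathsf P_J(k\cdot n)\mathsf P_J(z)$. Hence
$$
\cH\mathsf P_J=h_J\mathsf P_J,\qquad h_J=\frac12\int_{-1}^1\frac{1-\mathsf P_J(y)}{1-y}\,dy .
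$$
For any polynomial $F$ and $-1\leq z\leq1$, define
$$
\cK F(z)=\frac12\int_{-1}^1\frac{F(z)-F(y)}{|z-y|}\,dy
=\frac12\left(\int_{-1}^z+\int_1^z\right)\frac{F(z)-F(y)}{z-y}\,dy .
$$
The first expression shows that $\cK$ is symmetric in $L^2[-1,1]$. The second shows that it maps polynomials to polynomials without raising the degree. The $\mathsf P_J$ are therefore eigenfunctions of $\cK$, and evaluation at $z=1$ shows that the eigenvalues are the $h_J$. Thus $\cH=\cK$.

For $F(z)=f(z^2)$, the last integrand equals $(y+z)\,\delta(y^2)$, where $\delta(v)=(f(z^2)-f(v))/(z^2-v)$. Separating the parts that are odd and even in $y$ gives
$$
\cK F(z)=\frac12\int_1^{z^2}\delta(v)\,dv+z\int_0^z\delta(y^2)\,dy .
$$
The substitutions $v=rz^2+1-r$ and $y=rz$ yield the stated formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abr20} S.~Abreu, F.~Febres Cordero, H.~Ita, M.~Jaquier, B.~Page, M.~S. Ruf and V.~Sotnikov. Two-loop four-graviton scattering amplitudes. {\it Phys. Rev. Lett.} 124 (2020) 211601.

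\bibitem{ASS11} R.~Akhoury, R.~Saotome and G.~Sterman. Collinear and soft divergences in perturbative quantum gravity. {\it Phys. Rev.} D84 (2011) 104040.

\bibitem{ACK10} N.~Arkani-Hamed, F.~Cachazo and J.~Kaplan. What is the simplest quantum field theory? {\it JHEP} 09 (2010) 016.

\bibitem{BFHP21} P.~Baratella, C.~Fernandez, B.~von Harling and A.~Pomarol. Anomalous dimensions of effective theories from partial waves. {\it JHEP} 03 (2021) 287.

\bibitem{BHRSW22} P.~Baratella, D.~Haslehner, M.~Ruhdorfer, J.~Serra and A.~Weiler. RG of GR from on-shell amplitudes. {\it JHEP} 03 (2022) 156.

\bibitem{BBH95} G.~Barnich, F.~Brandt and M.~Henneaux. Local BRST cohomology in Einstein--Yang--Mills theory. {\it Nucl. Phys.} B455 (1995) 357.

\bibitem{BCC15} Z.~Bern, C.~Cheung, H.-H. Chi, S.~Davies, L.~Dixon and J.~Nohle. Evanescent effects can alter ultraviolet divergences in quantum gravity without physical consequences. {\it Phys. Rev. Lett.} 115 (2015) 211301.

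\bibitem{BCDE17} Z.~Bern, H.-H. Chi, L.~Dixon and A.~Edison. Two-loop renormalization of quantum gravity simplified. {\it Phys. Rev.} D95 (2017) 046013.

\bibitem{Bon80} G.~Bonneau. Zimmermann identities and renormalization group equation in dimensional renormalization. {\it Nucl. Phys.} B167 (1980) 261.

\bibitem{BM77} P.~Breitenlohner and D.~Maison. Dimensional renormalization and the action principle; Dimensionally renormalized Green's functions for theories with massless particles I, II. {\it Commun. Math. Phys.} 52 (1977) 11, 39, 55.

\bibitem{BC03} M.~B\"uchler and G.~Colangelo. Renormalization group equations for effective field theories. {\it Eur. Phys. J.} C32 (2003) 427.

\bibitem{CW16} S.~Caron-Huot and M.~Wilhelm. Renormalization group coefficients and the S-matrix. {\it JHEP} 12 (2016) 010.

\bibitem{CK01} A.~Connes and D.~Kreimer. Renormalization in quantum field theory and the Riemann--Hilbert problem II. {\it Commun. Math. Phys.} 216 (2001) 215.

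\bibitem{DG91} M.~J. Dugan and B.~Grinstein. On the vanishing of evanescent operators. {\it Phys. Lett.} B256 (1991) 239.

\bibitem{DGJP18} D.~C. Dunbar, J.~H. Godwin, G.~R. Jehu and W.~B. Perkins. Loop amplitudes in an extended gravity theory. {\it Phys. Lett.} B780 (2018) 41.

\bibitem{DN97} D.~C. Dunbar and P.~S. Norridge. Infinities within graviton scattering amplitudes. {\it Class. Quantum Grav.} 14 (1997) 351.

\bibitem{GW96} J.~Gomis and S.~Weinberg. Are nonrenormalizable gauge theories renormalizable? {\it Nucl. Phys.} B469 (1996) 473.

\bibitem{GS86} M.~H. Goroff and A.~Sagnotti. The ultraviolet behavior of Einstein gravity. {\it Nucl. Phys.} B266 (1986) 709.

\bibitem{HV74} G.~'t~Hooft and M.~Veltman. One-loop divergencies in the theory of gravitation. {\it Ann. Inst. H. Poincar\'e} A20 (1974) 69.

\bibitem{Kaz88} D.~I. Kazakov. On a generalization of renormalization group equations to quantum field theories of an arbitrary type. {\it Theor. Math. Phys.} 75 (1988) 440.

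\bibitem{KPV10} J.~Koschinski, M.~V. Polyakov and A.~A. Vladimirov. Leading infrared logarithms from unitarity, analyticity and crossing. {\it Phys. Rev.} D82 (2010) 014014.

\bibitem{Kre08} D.~Kreimer. A remark on quantum gravity. {\it Ann. Phys.} 323 (2008) 49.

\bibitem{KS09} D.~Kreimer and W.~D. van Suijlekom. Recursive relations in the core Hopf algebra. {\it Nucl. Phys.} B820 (2009) 682.

\bibitem{NS11} S.~G. Naculich and H.~J. Schnitzer. Eikonal methods applied to gravitational scattering amplitudes. {\it JHEP} 05 (2011) 087.

\bibitem{PS95} O.~Piguet and S.~P. Sorella. {\it Algebraic Renormalization}. Springer, 1995.

\bibitem{Pri22} D.~Prinz. Gauge symmetries and renormalization. {\it Math. Phys. Anal. Geom.} 25 (2022) 20.

\bibitem{Sol21} S.~N. Solodukhin. Renormalization group equations and the recurrence pole relations in pure quantum gravity. {\it Nucl. Phys.} B962 (2021) 115246.

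\bibitem{Sui08} W.~D. van Suijlekom. Renormalization of gauge fields using Hopf algebras. arXiv:0801.3170.

\bibitem{Tuc64} E.~O. Tuck. Some methods for flows past blunt slender bodies. {\it J. Fluid Mech.} 18 (1964) 619.

\bibitem{Ven92} A.~E.~M. van de Ven. Two-loop quantum gravity. {\it Nucl. Phys.} B378 (1992) 309.

\bibitem{Wei65} S.~Weinberg. Infrared photons and gravitons. {\it Phys. Rev.} 140 (1965) B516.

\end{thebibliography}
\end{document}
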